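\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}{Theorem}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{quest}{Question}
\newtheorem{prb}{Problem}
\theoremstyle{definition}
\newtheorem{rem}[dfn]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ort}{\operatorname{O}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\phi}{\varphi}

\title[Centroids of tangent sections and concurrent normals]{Centroids of tangent sections and the growth of the number of concurrent normals}
\author{Claude}
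\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a smooth convex body inside a ball in $\R^d$, how many hyperplane sections of the ball touch the body at their centroids? How many can be guaranteed if we are free to choose the ball? The second number, $N(d)$, is the number of concurrent normals that every such body must have. It was conjectured to be $2d$, and the known lower bound for $d\ge5$ was $6$.

We prove that $10\le N(d)\le d^{o(1)}$ for $d\ge5$. Thus $N(5)=10$, as predicted, but no lower bound of polynomial growth holds. Moreover, the bodies with at most $\eps d$ concurrent normals contain an open set as soon as $d$ is large. The lower bound comes from a microlocal study of the cohomology of sublevel sets. The upper bounds come from bodies with arbitrarily many independent rotational symmetries, at most two of which produce a sphere of normals through any given point.
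\end{abstract}

\maketitle

\section{Introduction}
\subsection{The setup}
Izmestiev \cite[Section 4]{Izm} fits the centroid of a set to a prescribed point by a projective transformation. For convex sets his theorem says that each interior point of a pointed cone is the centroid of exactly one bounded hyperplane section. If the cone is replaced by a convex body, then a section still exists, by results of Tricomi and Ascoli recalled in \cite{Izm}, and the issue becomes to count the sections; see \cite{Gru,PTW,JZ}. We consider the counting problem in which the point, too, is replaced by a convex body.

\begin{quest}\label{q:1}
Given convex bodies $K\subset\inn L$ in $\R^d$, how many support hyperplanes of $K$ touch $K$ at the centroid of their intersection with $L$?
\end{quest}

Haddad, Jim\'enez and Villa \cite{HJV} found at least $d$ of them when both bodies are origin-symmetric and $K$ is strictly convex. We assume no symmetry of $K$, take for $L$ a ball, and allow the ball to move.

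A convex body will be called \emph{smooth} if its boundary is $C^\infty$ with positive curvature. Denote by $n(K,p)$ the number of points of $\partial K$ whose normal line passes through $p$. The centroid of a section of a ball is the foot of the perpendicular from the center. Hence for a ball $L$ centered at $p$ the answer to Question \ref{q:1} is $n(K,p)$. For $p\in\inn K$ this is also the number of equilibria on a horizontal plane of a solid of shape $K$ with center of mass $p$.

\begin{quest}\label{q:2}
How does the number
\[
N(d)=\min_K\,\sup_{p\in\R^d}n(K,p)
\]
grow with $d$? The minimum is taken over all smooth convex bodies in $\R^d$.
\end{quest}

An ellipsoid with distinct axes gives $N(d)\le2d$. The \emph{concurrent normals conjecture} \cite[Problem A3]{CFG} asserts that every convex body has an interior point with at least $2d$ normals, so that $N(d)=2d$. It is classical for $d=2$. Heil \cite{Hei79,Hei85} proved it for $d=3$ and found six normals in all higher dimensions. Pardon \cite{Par} proved it for $d=4$ and $C^{1,1}$ boundaries. The later work \cite{MM,GP} locates points with six normals more precisely. For polytopes there are always $2d+2$ normals \cite{NPS}, and for a symplectic view of the conjecture see \cite{DE}.

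\subsection{Normals that cannot be avoided}
\begin{thm}\label{thm:Ten}
For every smooth convex body $K\subset\R^d$, $d\ge5$, there is a point $p\in\R^d$ with $n(K,p)\ge10$. In particular, $N(5)=10$.
\end{thm}

We do not claim that $p$ lies in $K$. It does lie in the convex hull of the centers of curvature, since outside this hull $n(K,p)$ is locally constant and hence equal to $2$. Therefore the conjecture in its original form holds in $\R^5$ for smooth bodies that contain their centers of curvature in the interior.

\subsection{Bodies with few normals}
In high dimensions the answer to Question \ref{q:2} is far from linear.

\begin{thm}\label{thm:Few}
For every $\eps>0$ there is a constant $C_\eps$ such that for every $d\ge2$ some smooth convex body $K\subset\R^d$ satisfies
\[
n(K,p)\le C_\eps d^{\,\eps}\quad\text{for all }p\in\R^d.
\]
Equivalently, every ball around $K$ has at most $C_\eps d^{\,\eps}$ sections that touch $K$ at their centroids.
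\end{thm}

Thus the conjecture is false, and it remains false with any positive power of $d$ in place of $2d$. Our constants are not explicit. The bodies in Theorem~\ref{thm:Few} are very special, but no linear lower bound holds for generic or real-analytic bodies either.

\begin{thm}\label{thm:Stable}
For every $\eps>0$ and all sufficiently large $d$ there is a non-empty set of smooth convex bodies $K\subset\R^d$, open in the $C^\infty$ topology on support functions, such that $n(K,p)\le\eps d$ for all $p\in\R^d$.
\end{thm}

This has a consequence for the centroids of caps. A solid floats in equilibrium if its center of mass and the centroid of the submerged cap lie on a line orthogonal to the water plane.

\begin{cor}\label{cor:Float}
Let $K$ belong to the open set of Theorem \ref{thm:Stable}, and let the submerged volume $\delta>0$ be sufficiently small. Then $K$ has at most $\eps d$ floating equilibria, wherever its center of mass is placed.
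\end{cor}

\subsection{Plan of the paper}
Section \ref{sec:Prelim} translates the problem into counting critical points.

Section \ref{sec:Ten} proves Theorem \ref{thm:Ten}. It relies on the book of Kashiwara and Schapira \cite{KS} and is independent of the later sections.

Section \ref{sec:Sym} contains the main construction. For every $l$ it gives a function with symmetry group $\Ort(V_1)\times\dots\times\Ort(V_l)$ such that the normals through any point form at most two spheres and a finite set of size bounded in terms of $l$.

In Section \ref{sec:Break} we break the symmetry. Quadratic forms give Theorem \ref{thm:Stable}, and a recursion gives Theorem \ref{thm:Few}.

Section \ref{sec:Open} lists what remains open.

\section{Normals as critical points}\label{sec:Prelim}
\subsection{Support functions}
Let $S(W)$ be the unit sphere of a Euclidean space $W$. We write $\nabla$ for the spherical and $\grad$ for the Euclidean gradient. For a smooth function $h$ on $S(W)$ and $p\in W$ put
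\[
h_p(u)=h(u)-\la p,u\ra,\qquad p^\top=p-\la p,u\ra u.
\]
If $h$ is the support function of a smooth body $K$, then the point of $\partial K$ with outer normal $u$ is $\nabla h(u)+h(u)u$. The normal line at this point contains $p$ if and only if $\nabla h(u)=p^\top$. Hence \emph{$n(K,p)$ is the number of critical points of $h_p$}.

Every smooth function on the sphere becomes the support function of a smooth body after adding a large constant, see \cite[Section 2.5]{Sch}. Thus convexity imposes no restriction on $h$. For large $\|p\|$ the function $h_p$ has exactly two critical points, both non-degenerate, and this is uniform over $C^2$-bounded sets of functions~$h$.

\begin{proof}[Proof of Corollary \ref{cor:Float}]
Let $\gamma(u)$ be the centroid of the cap of volume $\delta$ cut off from $K$ in the direction $u$, and put $h^\delta(u)=\la\gamma(u),u\ra$. This cap is the unique maximizer of $\int\la x,u\ra\,dx$ among the subsets of $K$ of volume $\delta$. Hence $h^\delta$ is a support function with support points $\gamma(u)$, and the equilibria for the center of mass $p$ are the critical points of $h^\delta_p$.

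By the Morse lemma with parameters, the cap of height $t^2$ has volume $t^{d+1}A(u,t)$, and its centroid lies at depth $t^2B(u,t)$, with $A>0$ and $B$ smooth up to $t=0$. Thus $t$ is a smooth function of $u$ and $\delta^{1/(d+1)}$. It follows that $h^\delta$ tends to the support function of $K$ in $C^\infty$ as $\delta\to0$.
\end{proof}

\subsection{Multiplicities}
The \emph{multiplicity} of a zero of a real-analytic map $\R^n\to\R^n$ means that of its complexification. It is finite if the complex zero is isolated, and the total multiplicity is conserved under small holomorphic perturbations \cite[\S5]{AGV}. We need the following standard consequence.

\begin{lem}\label{lem:Mult}
A zero of multiplicity $m<\infty$ of a real-analytic map $X$ has a neighborhood in which every smooth map sufficiently $C^m$-close to $X$ has at most $m$ zeros.
\end{lem}
\begin{proof}
A smooth function $g$ on a ball can be interpolated at any points $a_0,\dots,a_m$ by a polynomial of degree at most $m$ with coefficients $O(\|g\|_{C^m})$, compare \cite{Ker}. Indeed, write
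\[
g(x)=g(a_0)+\sum_i(x-a_0)_i\int_0^1\partial_ig(a_0+t(x-a_0))\,dt
\]
and interpolate the integrals at $a_1,\dots,a_m$ by induction. If $X+g$ had $m+1$ zeros, then so would a small polynomial perturbation of $X$.
\end{proof}

\section{Ten normals}\label{sec:Ten}
In this section $d\ge5$, $S=S^{d-1}$, and $h$ is the support function of $K$. We may assume that every $h_p$ has finitely many critical points. Cohomology is \v Cech cohomology over $\Q$.

\subsection{Births, deaths and switches}
Put $Z_{p,c}=\{u\in S\mid h_p(u)\le c\}$. For small $\eps>0$ consider the restriction maps
\[
r_k\colon H^k(Z_{p,c+\eps})\to H^k(Z_{p,c-\eps}).
\]
We say that a $k$-class \emph{is born} at $c$ if $r_k$ is not injective, and that a $k$-class \emph{dies} at $c$ if $r_k$ is not surjective.

\begin{dfn}
The value $c$ is a \emph{$k$-switch} for $p$ if a $k$-class dies and a $(k+1)$-class is born at $c$.
\end{dfn}

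\begin{lem}\label{lem:Count}
Suppose that for some $p$ there are two different values, each of which is a $0$-switch or a $2$-switch. Then $n(K,p')\ge10$ for some $p'$.
\end{lem}
\begin{proof}
Let $b_k$ and $d_k$ be the sums, over all critical values of $h_p$, of the dimensions of the kernel and the cokernel of $r_k$. Then $b_k-d_k=\dim H^k(S)$. Therefore
\[
\sum_c\dim H^*(Z_{p,c+\eps},Z_{p,c-\eps})=\sum_k(b_k+d_k)=2+2\sum_kd_k.
\]
As $d\ge5$, we have $b_1=d_1$ and $b_3=d_3$. So each of the two switches contributes at least $2$ to $\sum d_k$, and the left hand side is at least $10$. By Sard's theorem, $h_{p'}$ is a Morse function for some $p'$ arbitrarily close to $p$. The values $c\pm\eps$ stay regular, and the Morse inequalities give the result.
\end{proof}

\begin{lem}\label{lem:Nonzero}
For some $p$ and $c$ we have $H^1(Z_{p,c})\oplus H^2(Z_{p,c})\ne0$.
\end{lem}
\begin{proof}
Let $R_1(u)\le\dots\le R_{d-1}(u)$ be the principal radii of curvature. If $p$ lies at depth $c$ on the normal with direction $u$, then the Hessian of $h_p$ at $u$ has eigenvalues $R_i(u)-c$. If $R_2(u)<R_3(u)$ for some $u$, then some Morse function $h_p$ has a critical point of index $2$, and the lemma follows from the exact sequence of the pair.

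Otherwise $R_2$ has constant multiplicity at least $2$ on an open set. By the Codazzi equation its eigenspaces there are tangent to a foliation, and the corresponding center of curvature is constant along each leaf \cite[Chapter 2]{CR}. This center lies on infinitely many normals, contrary to our assumption.
\end{proof}

\subsection{The sheaf of sublevel sets and its truncations}
Let $X=\R^d\times\R$, and let $\pi\colon X\times S\to X$ be the projection. For a locally closed $Y\subset X\times S$ put $F_Y=R\pi_*\Q_Y$. Let $F=F_Z$, where
\[
Z=\{(p,c,u)\mid h(u)\le c+\la p,u\ra\}.
\]
The stalks of $F$ have cohomology $H^*(Z_{p,c})$. For a closed $T\subset S$, let $\Gamma_T$ be the convex cone generated by the covectors $(u,1)$, $u\in T$. We put $\Gamma_\emptyset=\{0\}$.

We use the following properties of the microsupport $\MS$ of a bounded complex of sheaves.
\begin{enumerate}
\item[(M1)] In a distinguished triangle, the microsupport of each term lies in the union of the other two. A complex has locally constant cohomology if and only if its microsupport lies in the zero section \cite[5.1.3, 5.4.5]{KS}.
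\item[(M2)] Under inverse image by a submersion, the microsupport is pulled back. If a smooth map $g$ is proper on the support of $E$, then every covector in $\MS(Rg_*E)$ pulls back to a covector in $\MS(E)$ at some point of the fiber \cite[5.4.4, 5.4.5]{KS}.
\item[(M3)] If $\MS(E)\cap\MS(E')$ lies in the zero section, then $\MS(R\mathcal Hom(E,E'))\subset\MS(E')-\MS(E)$, fiberwise \cite[5.4.14]{KS}.
\item[(M4)] If $\MS(E)\subset X\times\Gamma_T$, then the same holds for each truncation $\tau_{\le k}E$. The inclusion holds for $E=F_Y$ if $Y$ is closed and is mapped into itself by the translations by all vectors of $X$ on which $\Gamma_T$ is non-negative.
\end{enumerate}
The first part of (M4) follows from the cut-off lemma \cite[5.2.3 and \S3.5]{KS}. That lemma identifies the complexes in question with the inverse images from a coarser topology on $X$, and inverse images commute with truncation. The second part follows from \cite[5.3.8]{KS} and (M2).

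Truncation can create new covectors. The next lemma says that this happens only at switches.

\begin{lem}\label{lem:Trunc}
Let $C$ be the set of critical points of $h_p$ with value $c$. Then the fiber of $\MS(\tau_{\le k}F)$ over $(p,c)$ lies in $\Gamma_C$. If $c$ is not a $k$-switch for $p$, then it lies in the union of the rays $\Gamma_{\{u\}}$, $u\in C$.
\end{lem}
\begin{proof}
By Sard's theorem there are arbitrarily small disjoint closed balls $B_u\subset S$ around the points $u\in C$ with boundaries transverse to $\{h_p=c\}$. Let $B$ be their union and $B'=S\setminus\inn B$. Choose $\eps$ so small that $[c-\eps,c+\eps]$ contains no critical value of $h_p|_{B'}$ or $h_p|_{\partial B}$, and no critical value of $h_p$ other than $c$. Put $A_\pm=Z_{p,c\pm\eps}$.

For $(p',c')$ near $(p,c)$, the set $A=Z_{p',c'}$ satisfies $A_-\subset A\subset A_+$. Both inclusions become homotopy equivalences after intersecting with $B'$ or with $\partial B$. To see this, flow along a vector field tangent to $\partial B$ along which $h_p$, and hence $h_{p'}$, decreases. By the Mayer--Vietoris sequence, the restrictions
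\begin{equation}\label{eq:Exc}
\begin{aligned}
H^*(A,A_-)&\to H^*(A\cap B,A_-\cap B),\\
H^*(A_+,A)&\to H^*(A_+\cap B,A\cap B)
\end{aligned}
\end{equation}
are isomorphisms. The first one shows that near $(p,c)$ we have $F\cong F_Y$ with $Y=(X\times A_-)\cup(Z\cap(X\times B))$. By (M4), the fiber in question lies in $\Gamma_B$. Shrinking the balls proves the first claim.

Let $L_\pm$ be the constant complexes $F_{X\times A_\pm}$. By \eqref{eq:Exc}, near $(p,c)$ there are distinguished triangles
\[
\bigoplus_{u\in C}P_u\to F\to L_-\xrightarrow{+1},\qquad
L_+\to F\to\bigoplus_{u\in C}Q_u\xrightarrow{+1},
\]
where $P_u=F_{Z\cap(X\times(B_u\setminus A_-))}$ and $Q_u=F_{(X\times(A_+\cap B_u))\setminus Z}[1]$. The complexes $P_u$ and $Q_u$ are defined on all of $X$, each by a difference of two closed sets as in (M4) with $T=B_u$. By (M1) and (M4), they and their truncations have microsupport in $X\times\Gamma_{B_u}$.

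A distinguished triangle $E'\to E\to E''\xrightarrow{+1}$ yields a distinguished triangle of the truncations $\tau_{\le k}$ if the connecting map $\mathcal H^k(E'')\to\mathcal H^{k+1}(E')$ vanishes. The maps $r_k$ and $r_{k+1}$ factor through the cohomology of $A$. If no $k$-class dies at $c$, then $H^k(A)\to H^k(A_-)$ is onto, so the connecting map of the first triangle vanishes. If no $(k+1)$-class is born at $c$, then $H^{k+1}(A_+)\to H^{k+1}(A)$ is injective, so the connecting map of the second triangle vanishes. In either case (M1) puts the fiber into $\bigcup_u\Gamma_{B_u}$. Now shrink the balls.
\end{proof}

\subsection{Two switches over one point}
\begin{proof}[Proof of Theorem \ref{thm:Ten}]
Let $G=\tau_{\ge1}\tau_{\le2}F$ be the cone of $\tau_{\le0}F\to\tau_{\le2}F$. By Lemma \ref{lem:Nonzero}, $G\ne0$. For $(p,c)$ outside a compact set, $Z_{p,c}$ is empty, contractible or equal to $S$. Hence $G$ has compact support. By Lemma \ref{lem:Trunc}, the non-zero covectors in $\MS(G)$ have the form $t(v,1)$ with $t>0$.

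Define $\alpha,\beta\colon X\times(0,\infty)\to X$ by $\alpha(p,c,a)=(p,c+a)$ and $\beta(p,c,a)=(p,c)$. The inclusions $Z_{p,c}\subset Z_{p,c+a}$ induce a morphism $\alpha^{-1}G\to\beta^{-1}G$. It is non-zero, because $H^*(Z_{p,c})$ is the direct limit of $H^*(Z_{p,c+a})$ as $a\to0$. Let $E$ be the derived direct image of $R\mathcal Hom(\alpha^{-1}G,\beta^{-1}G)$ under the projection to $(0,\infty)$, which is proper on the support. Then $E\ne0$, but $E$ vanishes for large $a$. So $E$ is not locally constant, and $\MS(E)$ contains a non-zero covector at some $a>0$.

The covectors in $\MS(\alpha^{-1}G)$ have the form $t(v,1,1)$, and those in $\MS(\beta^{-1}G)$ have the form $t'(v',1,0)$. Hence (M3) applies. Together with (M2) it gives a point $(p,c,a)$ over which $t=t'>0$ and $v=v'$. That is, the same covector $(v,1)$ belongs to $\MS(G)$ over both $(p,c)$ and $(p,c+a)$.

Let $C$ and $C'$ be the sets of critical points of $h_p$ with values $c$ and $c+a$. By Lemma \ref{lem:Trunc}, $v\in\conv C\cap\conv C'$. As $C$ and $C'$ are disjoint subsets of the sphere, $v$ belongs to neither of them. By the second part of Lemma \ref{lem:Trunc}, each of $c$ and $c+a$ is a $0$-switch or a $2$-switch. It remains to apply Lemma~\ref{lem:Count}.
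\end{proof}

\begin{rem}
Comparing a sheaf with its vertical translates is Tamarkin's way of finding Reeb chords, see \cite{Tam,Gui}. The sheaf $F$ itself has no chords, and the point here is to apply the method to a truncation.
\end{rem}

\section{Functions with many rotational symmetries}\label{sec:Sym}
\subsection{Profiles}
Let $W=\R^k\oplus V_1\oplus\dots\oplus V_l$ be an orthogonal sum, in which the \emph{blocks} $V_i$ are non-zero. Write $u=(x,w_1,\dots,w_l)$ and $s_i=\|w_i\|^2$. The orbits of $\prod\Ort(V_i)$ on $S(W)$ are the points of
\[
\Delta=\Big\{(x,s)\ \Big|\ s_i\ge0,\ \|x\|^2+\sum s_i=1\Big\}.
\]
A \emph{profile} is a smooth function $F(x,s)$ defined near $\Delta$. For any dimensions of the blocks it defines a function $f(u)=F(x,s)$. Put
\[
\Lambda_i=2\frac{\partial F}{\partial s_i},\qquad q_i(u)=\grad f(u)-\Lambda_iu,\qquad\Omega_i=q_i(S(W)).
\]
The $V_m$-component of $q_i(u)$ is $(\Lambda_m-\Lambda_i)w_m$. In particular $q_i(u)\perp V_i$, and for $p=q_i(u)$ the whole $\Ort(V_i)$-orbit of $u$ is critical for $f_p$.

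The maps $q_i$ and the differences $\Lambda_m-\Lambda_i$ depend only on $F|_\Delta$. By eliminating $s_i$ with the equation of $\Delta$, we can write $f=H_i(v)$ on the sphere, where $v$ is the projection of $u$ to $V_i^\perp$. Then $q_i(u)=\grad H_i(v)$. Consider the following conditions.
\begin{enumerate}
\item[(A)] On $\Delta$ we have $\Lambda_{m+1}-\Lambda_m>\Lambda_m-\Lambda_1$ for $1\le m<l$. In particular, $\Lambda_1<\dots<\Lambda_l$.
\item[(B)] No point belongs to three of the sets $\Omega_i$.
\item[(C$_i$)] The map $\grad H_i$ is an injective immersion of the closed unit ball of~$V_i^\perp$.
\end{enumerate}
A \emph{model subspace} is a sum of $\R^k$ and one line from each block.

\begin{lem}\label{lem:Open}
Conditions {\rm(A)} and {\rm(B)} do not depend on the dimensions of the blocks and are $C^1$-open conditions on $F$. Under {\rm(A)}, condition {\rm(C$_i$)} does not depend on the dimensions and is $C^2$-open.
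\end{lem}
\begin{proof}
For (A) this is clear. The set $\Omega_i$ is invariant, and the orbits in it are described by the values on $\Delta$ of the map
\[
\bar q_i=\big(\partial_xF-\Lambda_ix,\ (|\Lambda_m-\Lambda_i|\sqrt{s_m})_m\big).
\]
This settles (B). Under (A), two points with the same image under $\grad H_i$ have parallel components $w_m$ and so lie in one model subspace. At a point of a model subspace, the Hessian of $H_i$ is the direct sum of the model Hessian and of the non-zero scalars $\Lambda_m-\Lambda_i$. So it suffices to check (C$_i$) in the model, where it is an open condition.
\end{proof}

To \emph{split off} coordinates $z$ from a block means to write $V_m=\R^r\oplus V_m'$ with $V_m'\ne0$ and to count $z\in\R^r$ as a part of $x$. This does not change $f$ or the maps $q_i$, so it preserves all three conditions. Afterwards we may add to $f$ terms that depend on $z$ arbitrarily.

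\subsection{Adding a block}
\begin{prp}\label{prp:Blocks}
For every $l\ge2$ there are a number $k$ and a profile with $l$ blocks that satisfies {\rm(A)} and {\rm(B)}.
\end{prp}
\begin{proof}
For $l=2$ take $F=s_2$. Given a profile with $l$ blocks, we divide $V_1$ into two blocks whose values of $\Lambda$ are close. Wherever both of them and a third block would have critical spheres, we remove the middle sphere.

\emph{Step 1: preparation.} The map $q_1$ sends the sphere $S(V_1)$ to a single point $p_*\in\R^k$. We first achieve $p_*\notin\Omega_m$ for all $m\ge2$. Split off a coordinate $z_m$ from each $V_m$, $m\ge2$, and add $cs_1\sum z_m$ to $F$, with $c\ne0$ small. Then the $z_m$-coordinate of $p_*$ is $c$, and that of $q_m(u)$ is $cs_1$. But $q_m(u)\in\R^k$ forces $s_1=0$. The property obtained is $C^1$-open.

Next eliminate $s_1$. Then $\Lambda_1=0$ and $f=H(v)$ with $v\in V_1^\perp$. We measure distances between orbits in the coordinates $(x,s_2,\dots,s_l)$.

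We may assume that $F$ is affine in $s_m$ near $s_m=0$, for each $m\ge2$. Indeed, let $\phi$ be a cutoff function equal to $1$ near $0$, and subtract from $F$
\[
\phi(s_m/c)\big(F-F|_{s_m=0}-s_m\,\partial_{s_m}F|_{s_m=0}\big).
\]
This term is $O(c)$ in $C^1$, and the operation preserves affine dependence on the other variables.

Let $Z_m\subset\Delta$ be the set of orbits on which $q_1\in\Omega_m$. These sets are compact, miss the origin, and are pairwise disjoint by (B). Also $s_m=0$ on~$Z_m$.

If $q_1(u)=q_m(u')$, then $u$ and $u'$ lie in different orbits. Otherwise $\bar q_1=\bar q_m$ at some point of $\Delta$. This forces $x=0$, and $2\Lambda_r=\Lambda_1+\Lambda_m$ for each $r$ with $s_r>0$, which contradicts (A). By compactness we can fix $\eta>0$ such that
\begin{itemize}
\item the orbits of such $u$ and $u'$ are always more than $2\eta$ apart;
\item the closed $3\eta$-neighborhoods of the $Z_m$ are disjoint and miss the origin;
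\item $F$ is affine in $s_m$ for $|s_m|\le\eta$.
\end{itemize}
Let $\beta_m>0$ be the square root of $\Lambda_m|_{s_m=0}$. With $v=(v',w_m)$ we have
\begin{equation}\label{eq:Lin}
H(v)=H(v',0)+\tfrac12\beta_m(v')^2\|w_m\|^2\qquad\text{for }s_m\le\eta.
\end{equation}

\emph{Step 2: the new function.} Let $a>0$ be small. The constants in $O(\cdot)$ will not depend on $a$. For each $m\ge2$ choose finitely many smooth functions $0\le\chi_\alpha\le1$, $\alpha\in I_m$, on the hyperplane $\{s_m=0\}$ such that
\begin{itemize}
\item the sets $\{\chi_\alpha=1\}$ cover the $\eta$-neighborhood of $Z_m$ in this hyperplane;
\item the supports have diameter at most $a^2$ and lie within $2\eta$ of $Z_m$;
\item every point lies in $O(1)$ of the supports.
\end{itemize}
A fine cubic grid provides them. Extend $\chi_\alpha$ to be independent of $s_m$. Let $0\le\psi\le1$ be smooth, equal to $1$ on $(-\infty,\eta/2]$ and to $0$ on $[\eta,\infty)$.

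For each $\alpha\in I_m$ split off a coordinate $z_\alpha$ from $V_m$ and a coordinate $y_\alpha$ from $V_1$. Divide the rest of $V_1$ into two blocks with indices $0$ and $1$. For $m\ge2$, the symbols $w_m$ and $s_m$ still refer to the whole old block, and orbits are those of the old group. Put $\xi_\alpha=\beta_mz_\alpha-\sqrt a\,y_\alpha$ and
\[
\tilde f=H(v)-\frac a2\big(\|y\|^2+\|w_0\|^2\big)
+2\sqrt a\,\delta\sum_{m\ge2}\sum_{\alpha\in I_m}\chi_\alpha\psi(s_m)\arctan\frac{\xi_\alpha}\delta.
\]
This defines a profile with $l+1$ blocks. The derivative of the last term with respect to $\xi_\alpha$ is
\[
\kappa_\alpha=\frac{2\sqrt a\,\chi_\alpha\psi(s_m)}{1+\xi_\alpha^2/\delta^2},\qquad\text{and}\qquad\sum_\alpha\kappa_\alpha=O(\sqrt a).
\]
Choose $\delta>0$ so small that the derivatives of the factors $\chi_\alpha\psi$ contribute only $O(a^2)$ to the first derivatives of the new profile. Then $\tilde\Lambda_0=-a$ and $\tilde\Lambda_1=0$, and both $\tilde q_0$ and $\tilde q_1$ equal $q_1+O(\sqrt a)$. For $m\ge2$ we have
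\[
\tilde\Lambda_m=\Lambda_m+O(\sqrt a),\qquad\tilde q_m=q_m+O(\sqrt a).
\]
Hence (A) holds for small $a$. By compactness of $\Delta$, so does (B), except possibly for the triples $(0,1,m)$.

Suppose that, for some $m\ge2$ and arbitrarily small $a$,
\begin{equation}\label{eq:Triple}
p=\tilde q_0(u^0)=\tilde q_1(u^1)=\tilde q_m(u^m).
\end{equation}
By compactness, the orbits of $u^0$ and $u^1$ approach $Z_m$ as $a\to0$, and both stay more than $2\eta$ away from the orbit of $u^m$. So near $u^0$ and $u^1$ only the terms with $\alpha\in I_m$ are present, $\psi=1$, and \eqref{eq:Lin} holds. Moreover,
\begin{equation}\label{eq:Off}
\text{if $\alpha\in I_m$ and $\chi_\alpha\ne0$ at $u^0$ or at $u^1$, then $\kappa_\alpha(u^m)=0$.}
\end{equation}

\emph{Step 3: no $\chi_\alpha$ with $\alpha\in I_m$ is non-zero at both $u^0$ and $u^1$.} Write $\beta=\beta_m$, and regard $\kappa=(\kappa_\alpha)_{\alpha\in I_m}$ as a vector in $V_m$. Let $p'$ and $p_m$ be the components of $p$ that correspond to $v'$ and $w_m$. Equation \eqref{eq:Triple} at $u^m$ gives
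\begin{equation}\label{eq:pm}
p_m=(\beta\kappa)(u^m)=O(\sqrt a).
\end{equation}
Put $\tau=a$ at $u^0$ and $\tau=0$ at $u^1$. At these two points \eqref{eq:Triple} gives
\begin{gather}
(\beta^2+\tau)w_m+\beta\kappa=p_m,\label{eq:wm}\\
\grad H(v',0)+\big(\beta\|w_m\|^2+\la\kappa,w_m\ra\big)\grad\beta+\tau v'=p'+O(a^2).\label{eq:vprime}
\end{gather}
Hence $w_m=O(\sqrt a)$. By \eqref{eq:Off} and \eqref{eq:pm} we have $\la\kappa,p_m\ra=0$ at both points. Therefore
\[
\beta\|w_m\|^2+\la\kappa,w_m\ra=\frac{\la p_m,w_m\ra-\tau\|w_m\|^2}\beta=\frac{\|p_m\|^2}{\beta^3}+O(a^2),
\]
and \eqref{eq:vprime} becomes
\begin{equation}\label{eq:E}
\grad E(v')+\tau v'=p'+O(a^2),\qquad E(v')=H(v',0)-\frac{\|p_m\|^2}{2\beta(v')^2}.
\end{equation}
The function $E$ is the same for both points. As a function of the orbit it is bounded in $C^2$. For $r\ge2$, $r\ne m$, the derivative $e_r=2\partial E/\partial s_r$ is bounded below by a positive constant.

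Assume that the orbits of $v'(u^0)$ and $v'(u^1)$ are at most $a^2$ apart. Comparing the $x$-components of \eqref{eq:E} at the two points gives $ax=O(a^2)$ at $u^0$. Comparing the squared norms of the $V_r$-components gives $(e_r+a)^2s_r=e_r^2s_r+O(a^2)$, so that $s_r=O(a)$. Then the orbit of $u^0$ tends to the origin, which is not in $Z_m$. This contradiction completes the step.

\emph{Step 4: the middle sphere does not exist.} Choose $\alpha\in I_m$ with $\chi_\alpha(u^1)=1$. By \eqref{eq:Off} and \eqref{eq:pm}, the $z_\alpha$-coordinate of $p$ is zero. The $y_\alpha$-coordinate of $p=\tilde q_0(u^0)$ equals $-\sqrt a\,\kappa_\alpha(u^0)$, which is zero by Step 3. The same two coordinates of $p=\tilde q_1(u^1)$ now give
\[
\beta^2z_\alpha+\beta\kappa_\alpha=0,\qquad-ay_\alpha-\sqrt a\,\kappa_\alpha=0
\]
at $u^1$. Hence $\beta z_\alpha=\sqrt a\,y_\alpha=-\kappa_\alpha$, and so $\xi_\alpha=0$. But then $\kappa_\alpha=2\sqrt a$ and $y_\alpha=-2$, which is impossible on the unit sphere.
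\end{proof}

\begin{rem}
In the plane $(y_\alpha,z_\alpha)$ the middle sphere is a saddle, and the added term pushes it along the level line $\xi_\alpha=0$ out of the orbit space. This was suggested by the handle splitting of Borodzik, N\'emethi and Ranicki \cite{BNR}, which treats a single function. Here one modification has to work for all $p$ at once.
\end{rem}

\subsection{One sphere for each block}
A block may still produce many critical spheres for the same $p$. We move them to different values of $p$ with the help of new coordinates. Pulling apart the sheets of a map to lower its multiplicity is a theme of \cite{Gro}.

\begin{lem}\label{lem:Sep}
Let $F$ satisfy {\rm(A)}. After splitting off $k+l-1$ coordinates from $V_i$, an arbitrarily $C^\infty$-small perturbation of $F$ satisfies {\rm(C$_i$)}.
\end{lem}
\begin{proof}
Write $H_i(v)=\Phi(\phi)$, where $\phi=(x,(s_m)_{m\ne i})$ ranges over a compact convex set. Let $T$ exceed the norm of the Hessian of $\Phi$ on this set. For each coordinate $\phi_\alpha$ split off a coordinate $z_\alpha$ from $V_i$. Put $\tau_\alpha=1$ for the coordinates of $x$, and $\tau_m=\operatorname{sign}(\Lambda_m-\Lambda_i)$ for the coordinate $s_m$. With $c>0$ small, perturb $F$ so that the new $H_i$ is
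\[
\Phi(\phi)+\sum_\alpha\Big(cz_\alpha\phi_\alpha-\frac{\tau_\alpha c^2}{2T}z_\alpha^2\Big).
\]
Put $P=\grad\Phi(\phi)+cz$. The gradient of the new $H_i$ has components $P_\alpha$ in the $x$-directions, $2P_mw_m$ in $V_m$, and $c\phi_\alpha-\tau_\alpha c^2z_\alpha/T$ in the $z$-directions. For small $c$ we have $\tau_mP_m>0$.

Take two points with the same gradient, and let a dot denote the difference of the values of a quantity at them. The $z$-components give $c\dot z_\alpha=\tau_\alpha T\dot\phi_\alpha$. By the choice of $T$,
\[
\sum_\alpha\tau_\alpha\dot P_\alpha\dot\phi_\alpha>0\qquad\text{unless }\dot\phi=0.
\]
However, $\dot P_\alpha=0$ in the $x$-directions. Also $\tau_m\dot P_m\dot s_m\le0$, since $P_m^2s_m$ takes the same value at both points. So $\dot\phi=0$, and then $\dot z$, $\dot P$ and all $\dot w_m$ vanish. This proves injectivity.

Now let the dot denote the derivative along a vector in the kernel of the Hessian. Then $\dot P_mw_m+P_m\dot w_m=0$ gives $\tau_m\dot P_m\dot s_m=-2|P_m|\,\|\dot w_m\|^2\le0$, and the same argument shows that the vector is zero.
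\end{proof}

\subsection{The critical set}
\begin{prp}\label{prp:Good}
For every $l\ge2$ there are numbers $k$, $D$ and a polynomial profile with $l$ blocks and $|F|\le\frac12$ on $\Delta$ with the following property. For any dimensions of the blocks and any $p\in W$, the critical set of $f_p$ is a disjoint union of
\begin{enumerate}
\item finitely many points of total multiplicity at most $D$;
\item at most two \emph{resonant orbits} $\{v_0\}\times\{w\in V_i\mid\|w\|^2=1-\|v_0\|^2\}$, where $\grad H_i(v_0)=p$ and the Hessian of $H_i$ at $v_0$ is non-degenerate.
\end{enumerate}
For a resonant orbit, let $v(\mu)$ be the solution of $\grad H_i(v)+\mu v=p$ with $v(0)=v_0$, and put $\sigma(\mu)=1-\la v(\mu),v(\mu)\ra$. Then the order of vanishing of $\sigma$ at $0$ satisfies $\ord\sigma+2\le D$.
\end{prp}
\begin{proof}
Start with Proposition \ref{prp:Blocks}, apply Lemma \ref{lem:Sep} to each block in turn, and approximate by a polynomial. By Lemma \ref{lem:Open} we get (A), (B) and all (C$_i$).

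Let $u_1,\dots,u_{k+l}$ be the coordinates in a model subspace, and let $M\ge4$ be even and greater than $\deg f$. Add a small multiple of $\Psi=\sum2^{\alpha(M-2)}u_\alpha^M$, which is a polynomial in $x$ and $s$. We claim that in the model the system
\begin{equation}\label{eq:Lagr}
\grad f(u)-tu=p,\qquad\la u,u\ra=1
\end{equation}
now has finitely many complex solutions for each $p$. Otherwise the solutions $u$ form an unbounded algebraic set. A limit direction $u\ne0$ then satisfies $\sum u_\alpha^2=0$, and $\grad\Psi(u)$ is a multiple of $u$. The latter means that $2^\alpha|u_\alpha|$ is the same for all non-zero coordinates. So the first non-zero term of $\sum u_\alpha^2$ dominates the rest, a contradiction. By B\'ezout's theorem, the total multiplicity is at most $D=2M^{k+l}$. Finally, scale $F$ to get $|F|\le\frac12$.

Consider real solutions of \eqref{eq:Lagr} in $W$. Those with $t=\Lambda_i$ are the solutions of $q_i(u)=p$. By (A), (B) and (C$_i$) they form at most two disjoint resonant orbits. All other solutions have $w_i=p_i/(\Lambda_i-t)$, so they lie in any model subspace through $p$. Their multiplicities are the same as in the model, because each additional equation is a new coordinate times a unit. This proves (1) and (2).

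The curve $v(\mu)$ also lies in a model subspace through $p$. If $\sigma(0)=0$, then near $(v_0,0)$ the model system reduces to $\mu w=0$, $w^2=\sigma(\mu)$, where $\mu=\Lambda_i-t$. Its multiplicity is $\ord\sigma+2$.
\end{proof}

\section{Breaking the symmetry}\label{sec:Break}
Fix $l$, and let $k$, $D$ and $f$ be as in Proposition \ref{prp:Good}. For $d\ge k+2l$ choose blocks of nearly equal dimensions with $\dim W=d$. Then $2\le\dim V_i\le\lceil d/l\rceil$.

\subsection{Quadratic perturbations}
\begin{proof}[Proof of Theorem \ref{thm:Stable}]
Let $w_{ij}$ be orthonormal coordinates in $V_i$, and put $h=f+\frac c2\sum_{i,j}jw_{ij}^2$. We claim that for small $c>0$ and all $p$, the real critical points of $h_p$ have total multiplicity at most $4\lceil d/l\rceil+3D$. For large $\|p\|$ this is clear. By compactness it suffices to consider $c\to0$ and $p\to p_0$. The critical points then approach the critical set of $f_{p_0}$, whose non-resonant points account for multiplicity at most $D$.

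Near a resonant orbit write $u=(v,w)$ and $p=(q,\pi)$ with $w,\pi\in V_i=\R^r$. Then $\pi\to0$, and the Lagrange multiplier $\mu$ tends to $0$. The equation for $v$ has a holomorphic solution on a fixed disk $|\mu|\le\mu_0$. We choose the disk so that $\sigma$ does not vanish on it except possibly at $0$. There remains the system
\[
(\mu+cj)w_j=\pi_j\quad(1\le j\le r),\qquad\sum w_j^2=\tilde\sigma(\mu),
\]
where $\tilde\sigma\to\sigma$ uniformly on the disk. For any complex solution, $\mu$ is a zero of
\[
\tilde\sigma(\mu)\prod_j(\mu+cj)^2-\sum_j\pi_j^2\prod_{j'\ne j}(\mu+cj')^2.
\]
By Rouch\'e's theorem this function has $2r+\ord\sigma$ zeros in the disk. Each of them gives at most two vectors $w$, so the solutions are isolated. After a generic small change of the right hand sides, the solutions are simple and all $\pi_j\ne0$, so that $\mu$ determines $w$. Hence the total multiplicity is at most $2r+D$. This proves the claim.

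By Lemma \ref{lem:Mult} and compactness, for every $g$ in a $C^\infty$-neighborhood of $h$ and every $p$, the function $g_p$ has at most $4\lceil d/l\rceil+3D$ critical points. For $l>4/\eps$ and large $d$ this is less than $\eps d$.
\end{proof}

\subsection{Flat perturbations}
To prove Theorem \ref{thm:Few} we replace the quadratic form on each block by a function that itself has few normals. The induction needs a count that tolerates a restricted class of errors.

\begin{dfn}
For a smooth function $h\colon S(W)\to[-1,1]$, let $\nu(h)$ be the least number $n\ge2$, possibly infinite, with the following property. For every sequence $p_j\in W$ and every sequence of functions $\lambda_j\to1$ in $C^\infty([-2,2]^2)$, the equation
\begin{equation}\label{eq:Robust}
\nabla h(u)=\lambda_j\Big(h(u),\frac{\la p_j,u\ra}{1+\|p_j\|}\Big)\,p_j^\top
\end{equation}
has at most $n$ solutions for all large $j$.
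\end{dfn}

Every $h_p$ has at most $\nu(h)$ critical points. If $\|p_j\|\to\infty$, then division by $\|p_j\|$ shows that \eqref{eq:Robust} has two solutions for large $j$. So only convergent sequences $p_j$ matter. For a quadratic form with distinct eigenvalues, the system \eqref{eq:Lagr} always has finitely many complex solutions. By B\'ezout's theorem and Lemma~\ref{lem:Mult}, $\nu$ is finite for such a form.

Put $\chi(\rho)=e^{-1/\rho}$. For a smooth function $g$ on $S(V)$, the function $G(w)=\chi(\|w\|)\,g(w/\|w\|)$ is smooth on $V$ and vanishes to infinite order at~$0$.

\begin{prp}\label{prp:Rec}
Let $g_i\colon S(V_i)\to[-1,1]$ satisfy $\nu(g_i)\le n$, and let $G_i$ be as above. Then for small $\eps>0$ the function $h=f+\eps\sum G_i(w_i)$ satisfies $\nu(h)\le2n+5D$.
\end{prp}
\begin{proof}
Otherwise a diagonal choice gives $\eps_j\to0$, $p_j\to p$ and $\lambda_j\to1$ such that \eqref{eq:Robust}, with $\eps=\eps_j$, has more than $2n+5D$ solutions. The difference of its two sides tends to $\nabla f_p$ in $C^\infty$. By Lemma \ref{lem:Mult}, at most $D$ solutions approach the non-resonant points. We show that at most $n+2D$ approach a resonant orbit. We pass to subsequences freely and often drop the index $j$.

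Write $u=(v,w)$ and $p_j=(q,\pi)$ with $w,\pi\in V_i$, and put $g=g_i$, $G=G_i$. Then $\pi\to0$. On the sphere $h=\tilde H(v)+\eps G(w)$, where $\tilde H\to H_i$ in $C^\infty$. With a multiplier $\mu$, equation \eqref{eq:Robust} reads
\[
\grad\tilde H(v)+\mu v=\lambda q,\qquad\eps\grad G(w)+\mu w=\lambda\pi.
\]
Here $\lambda$ is a function of $v$ and of
\[
z=\eps G(w),\qquad y=\la\pi,w\ra
\]
that tends to $1$ in $C^\infty$. By the implicit function theorem, the first equation determines $v$ as a function of $(\mu,z,y)$ on a fixed neighborhood of $0$. There remains the system
\begin{equation}\label{eq:Red}
\mu w+\eps\grad G(w)=L(\mu,z,y)\,\pi,\qquad\|w\|^2=\Sigma(\mu,z,y),
\end{equation}
where $L\to1$ and $\Sigma\to\sigma(\mu)$ in $C^\infty$. The solutions to be counted satisfy $\mu\to0$ and $\|w\|^2\to\sigma(0)$ uniformly.

Write $w=\rho\theta$ with $\rho=\|w\|$. Call a solution \emph{spherical} if $\sigma(0)>0$, or if $\rho>0$ and $\|\pi\|\le\rho^5$.

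\emph{There are at most $n$ spherical solutions.} The radial and tangential parts of the first equation in \eqref{eq:Red} are
\begin{equation}\label{eq:Polar}
\mu\rho=L\la\pi,\theta\ra-\eps\chi'(\rho)g(\theta),\qquad\eps\frac{\chi(\rho)}\rho\nabla g(\theta)=L\pi^\top.
\end{equation}
Suppose that spherical solutions exist, put $r=\sqrt{\Sigma(0,0,0)}$, and substitute
\[
\rho=r+r^2\xi,\qquad\mu=r^3\zeta.
\]
We claim that $r>0$ and that $\xi$, $\zeta$ and $\|\pi\|/r^4$ tend to $0$. For $\sigma(0)>0$ this is clear. For $\sigma(0)=0$, the radial equation gives $\mu=O(\rho^4)$, while $z,y=O(\rho^6)$. Hence $\rho^2=r^2+O(\rho^4)$, and the claim follows.

Put
\[
P=\frac{r\pi}{\eps\chi(r)},\qquad b=\frac{\eps\chi(r)}r+\|\pi\|,\qquad Z=g(\theta),\qquad Y=\frac{\la P,\theta\ra}{1+\|P\|}.
\]
Then $z=\eps\chi(\rho)Z$ and $y=\rho bY$. The radial equation and the second equation in \eqref{eq:Red} become
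\begin{equation}\label{eq:Scaled}
\zeta(1+r\xi)=\frac{LbY-\eps\chi'(\rho)Z}{r^4},\qquad
2\xi+r\xi^2=\frac{\Sigma(r^3\zeta,z,y)-\Sigma(0,0,0)}{r^3}.
\end{equation}
Regard $(Z,Y)\in[-2,2]^2$ as free parameters. We have
\[
\chi(\rho)=\chi(r)\exp\frac\xi{1+r\xi},\qquad\frac{\eps\chi(r)}{r^6}\to0,\qquad\frac b{r^4}\to0.
\]
So, with $r_0=\sqrt{\sigma(0)}$, the system \eqref{eq:Scaled} converges in $C^\infty$ near $\xi=\zeta=0$ to
\[
\zeta(1+r_0\xi)=0,\qquad2\xi+r_0\xi^2=\zeta\int_0^1\sigma'(tr_0^3\zeta)\,dt.
\]
The origin is a non-degenerate solution of the limit system. Hence \eqref{eq:Scaled} determines $\xi$ and $\zeta$ as functions of $(Z,Y)$ that tend to $0$ in $C^\infty$. The tangential equation in \eqref{eq:Polar} now reads
\[
\nabla g(\theta)=\tilde\lambda(Z,Y)\,P^\top,\qquad\tilde\lambda=L\,\frac\rho r\,\frac{\chi(r)}{\chi(\rho)}\to1\quad\text{in }C^\infty.
\]
This is \eqref{eq:Robust} for $g$. It has at most $n$ solutions $\theta$, and $\theta$ determines $\rho$ and $\mu$.

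\emph{There are at most $2D$ other solutions.} Now $\sigma(0)=0$. If $\pi=0$, then the other solutions have $w=0$ and $\Sigma(\mu,0,0)=0$. By Rolle's theorem there are at most $\ord\sigma$ of them.

Let $\pi\ne0$, and put $\omega=\|\pi\|^{1/5}$. The other solutions have $0<\rho<\omega$. On the ball $\|w\|\le4\omega$, the function $G$ and each of its derivatives are $O(\omega^m)$ for every $m$. Hence \eqref{eq:Red} gives $|\mu|\ge\omega^4/2$. Fix a small $\mu_0>0$, and let $J$ be the union of the two intervals $\omega^4/2\le|\mu|\le\mu_0$. For $\mu\in J$ the map
\[
w\mapsto\mu^{-1}\big(L(\mu,\eps G(w),\la\pi,w\ra)\,\pi-\eps\grad G(w)\big)
\]
sends the ball into itself and has Lipschitz constant $O(\omega^6)$. Its fixed point $w(\mu)$ is smooth. Implicit differentiation bounds each derivative of $w(\mu)$ by a power of $1/\omega$. Therefore the functions
\[
z=\eps G(w(\mu)),\quad e_1=\eps\la\grad G(w(\mu)),w(\mu)\ra,\quad e_2=\eps\la\grad G(w(\mu)),\pi\ra
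\]
tend to $0$ with all derivatives, uniformly on $J$.

Take the scalar products of the first equation in \eqref{eq:Red} with $w$ and with $\pi$. At a solution we get
\[
Ly=\mu\Sigma+e_1,\qquad\mu y+e_2-L\|\pi\|^2=0.
\]
The first equation determines $y$ as a smooth function of $(\mu,z,e_1)$ that tends to $\mu\sigma(\mu)+e_1$ in $C^\infty$. Substitute this function into the second equation, also in the argument of $L$. We find that $\mu$ is a zero of a function on $J$ whose difference from $\mu^2\sigma(\mu)$ tends to $0$ with all derivatives. For small $\mu_0$, its derivative of order $\ord\sigma+2\le D$ does not vanish on $J$. By Rolle's theorem it has at most $D$ zeros on each of the two intervals. Since $\mu$ determines $w$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Few}]
Let $\nu_d$ be the least number such that in each dimension $2\le d'\le d$ there is a function on $S^{d'-1}$ with $\nu\le\nu_d$. Quadratic forms show that $\nu_d<\infty$. By Proposition \ref{prp:Rec},
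\[
\nu_d\le2\nu_{\lceil d/l\rceil}+5D+\nu_{k+2l}\qquad\text{for }d\ge k+2l.
\]
Hence $N(d)\le\nu_d\le C_l\,d^{\,\log2/\log l}$. It remains to choose $l\ge2^{1/\eps}$.
\end{proof}

\section{Open questions}\label{sec:Open}
\subsection{The order of growth}
We have no useful bound on $D$ in terms of $l$, and the argument of Section \ref{sec:Ten} produces only two switches.

\begin{prb}
Is $N(d)$ bounded? If not, does it grow at most like a power of $\log d$?
\end{prb}

\subsection{Small dimensions}
\begin{prb}
Can the point in Theorem \ref{thm:Ten} always be chosen inside $K$? Is $N(6)=12$?
\end{prb}

\subsection{Other outer bodies}
Question \ref{q:1} is affinely invariant, so our results hold when $L$ is an ellipsoid of a given shape.

\begin{prb}
Is there an analogue of Theorem \ref{thm:Few} for the homothetic copies of an arbitrary smooth convex body $L$?
\end{prb}

\end{document}
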